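# The critical jump and the essential singularity of inverse-square percolation on ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** For percolation on $\mathbb Z$ with edge probabilities decaying like $\beta/|u-v|^2$, we prove the conjectured identity $\beta_c\theta(\beta_c)^2=1$. We also obtain exact asymptotics at and near the critical point. The critical cluster tail decays like $1/\log n$, the percolation density has a cusp with exponent $2/3$, and the logarithm of the susceptibility diverges with exponent $2/3$.

## 1. Introduction

Let $J:\{1,2,\dots\}\to[0,\infty)$ satisfy $J(1)>0$ and $J(n)=n^{-2}+O(n^{-3})$. Join $u,v\in\mathbb Z$ independently with probability $1-e^{-\beta J(|u-v|)}$, and let $\mathcal C(u)$ be the cluster of $u$. Put
$$\theta(\beta)=\mathbb P(|\mathcal C(0)|=\infty),\qquad \chi(\beta)=\mathbb E|\mathcal C(0)|,\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\},\qquad \theta_c=\theta(\beta_c).$$

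**Theorem.**

**(A)** $\beta_c\theta_c^2=1$.

**(B)** $\mathbb P_{\beta_c}(n\le|\mathcal C(0)|<\infty)\sim\dfrac{\theta_c}{4\log n}$ as $n\to\infty$.

**(C)** There is a constant $\mathfrak a=\mathfrak a(J)\in(0,\infty)$ such that, as $t\downarrow0$,
$$\theta(\beta_c+t)-\theta_c\sim\frac{\theta_c\,\mathfrak a}{2}\,t^{2/3},\qquad \log\chi(\beta_c-t)\sim\frac{2\pi}{\sqrt3\,\mathfrak a}\,t^{-2/3}.$$

In particular $(\theta(\beta_c+t)/\theta_c-1)\log\chi(\beta_c-t)\to\pi/\sqrt3$ for every such $J$.

### Previous results

Newman and Schulman [NS] proved that $\beta_c<\infty$. Aizenman and Newman [AN] proved that $\theta(\beta)>0$ implies $\beta\theta(\beta)^2\ge1$. Since $\theta$ is right-continuous, this gives $\beta_c\theta_c^2\ge1$. Duminil-Copin, Garban and Tassion [DGT] gave short proofs of both results.

Equality is known as the Imbrie–Newman conjecture; see [ACCN, IN]. Bäumler and Hutchcroft [BH] proved an analogue on the hierarchical lattice. For the Ising chain, recent preprints of Bhattacharya [B1, B2] establish the jump identity, inverse-logarithmic critical correlations, a square-root cusp, and lower bounds on the subcritical susceptibility.

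Cardy's non-rigorous renormalisation [C], which extends [AYH], predicts the exponent $2/(q+2)$ for the $q$-state Potts chain. See [LM] for simulations. Part (C) proves this prediction for $q=1$. To our knowledge, all three parts of the Theorem were open.

### Method

We adapt the scheme by which Georgakopoulos and Haslegrave [GH] bound the mean cluster size in their splitting model. They differentiate a cluster observable with respect to scale and follow the few edges that can affect it. Conditioning on a rare event adds only boundedly many edges to a Poisson family, and each scale has a fixed chance of erasing their effect. On $\mathbb Z$ that effect decays at exactly the marginal rate, so we compute the derivative to second order.

The growing edge cutoff is as in Hutchcroft [H]. Estimate (3) and Lemma 6 adapt [DGT], and the picture of "kinks" comes from [AYH, C].

Besides [NS] and [AN], we use the Harris, McDiarmid and Hoeffding inequalities, the Mecke formula, and the following criterion [DT]. If $S\ni0$ is finite and
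$$\sum_{u\in S,\,v\notin S}\beta J(|u-v|)\,\mathbb P(0\leftrightarrow u)\le\tfrac12,\quad\text{then}\quad\chi\le2|S|.\tag{1}$$

### Conventions

We take $\beta\in[\beta_c/2,2\beta_c]$. The constants $c,C$ are positive, may depend on $J$, and may change from line to line. Scales in estimates are large.

The configuration $\omega$ has a Poisson number of edges between $u$ and $v$, with mean $\mu(|u-v|)$. Normally $\mu=\beta J$, but Lemmas 3–5 and Section 5 allow any $\beta J\le\mu\le2\beta J$. Each edge has *length* $|u-v|$ plus an independent uniform variable on $[0,1]$. Let $\omega_s$ consist of the edges of length at most $s$, and let $\mathcal C_s(u)$ be its clusters. An edge *touches* a set if it has an endpoint there. Diameters are Euclidean.

## 2. Local structure

A cluster of $\omega_s$ is *big* if its diameter exceeds $3s$, and *small* otherwise. A vertex $u$ is *$s$-live* if its cluster is big, and *$s$-dead* otherwise. This depends only on the edges inside $[u-4s,u+4s]$.

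The *$s$-sites* are the multiples of $\lfloor s\rfloor$. An $s$-site $i$ is *good* if the $s$-live vertices of $[i-10s,i+10s]$ meet every subinterval of length $s$ and are all connected in $\omega_s$ inside $[i-20s,i+20s]$. Otherwise it is *$s$-bad*. Put
$$\vartheta(s)=\mathbb P(0\text{ is $s$-live}),\qquad q(s)=\mathbb P(0\text{ is $s$-bad}),$$
$$m(s)=s^{-1}\,\mathbb E\big[1+\operatorname{diam}\mathcal C_s(0);\ \operatorname{diam}\mathcal C_s(0)\le200s\big].$$

**Lemma 1.** Let $H\subset\mathbb Z$. Let $\mathcal C$ be the set of vertices connected in $\omega_L|_H$ to a given subset of $H\cap(-\infty,0]$. For $k\ge4$,
$$\mathbb P\big(\max\mathcal C>kL,\ |\mathcal C\cap(0,kL]|\le ckL\big)\le C/k.$$

*Proof.* For $z\ge0$, define $\mathcal C^z$ like $\mathcal C$, using only vertices at most $z$. Call $z$ *sparse* if $|\mathcal C^z\cap(z-j,z]|\le\delta j$ for all $1\le j\le L$, where $\delta$ is a small constant.

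If $z<\max\mathcal C$ is sparse, then $\max\mathcal C^z=z-j$ for some $1\le j<L$. Given such a set $\mathcal C^z$, summation by parts shows that the expected number of edges from it to $(z,\infty)$ is at most $C\delta(1+\log(L/j))$. If there is no such edge, then $\max\mathcal C=z-j$. For small $\delta$, therefore,
$$\sum_z\mathbb P(z\text{ sparse},\ \max\mathcal C^z=z-j)\le C(L/j)^{1/2}\sum_z\mathbb P(\max\mathcal C=z-j)\le C(L/j)^{1/2}.$$
Summing over $j$, the expected number of sparse $z<\max\mathcal C$ is at most $CL$.

Cover the non-sparse points of $[L,kL]$ greedily from the right by disjoint intervals in which $\mathcal C$ has density above $\delta$. This shows that there are at most $|\mathcal C\cap(0,kL]|/\delta$ of them. Markov's inequality finishes the proof. ∎

Let $\mathcal C_\infty$ be the union of the infinite clusters. Given $\omega_s$ with $|\mathcal C_s(0)|\le Rs$, no longer edge touches $\mathcal C_s(0)$ with probability at least $e^{-CR}$. Hence $\mathbb P(k<|\mathcal C_s(0)|\le Rs)\le e^{CR}\,\mathbb P(k<|\mathcal C(0)|<\infty)$. Letting $s\to\infty$ and then $k\to\infty$ gives
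$$\mathbb P(0\in\mathcal C_\infty,\ |\mathcal C_s(0)|\le Rs)\to0\quad\text{for every }R.\tag{2}$$

**Lemma 2.** If $\theta=\theta(\beta)>0$, then $\vartheta(s)\to\theta$, $m(s)\to0$ and $q(s)\to0$.

*Proof.* The first two limits follow from (2). For the third, fix a large $k$ and put $V=[-15s,15s]$ and $W=[-20s,20s]$. We first show that, with high probability, one cluster $G$ of $\omega_{s/k}|_W$ contains all but $o(s)$ vertices of $\mathcal C_\infty\cap V$.

Choose $L$ with $s/L\to\infty$ sufficiently slowly. By (2) and Lemma 1 (with its reflection), all but $o(s)$ vertices of $\mathcal C_\infty\cap V$ lie in clusters of $\omega_L|_W$ of size at least $cs$. There are boundedly many such clusters. Along any subsequence we can pass to a further subsequence and a coupling in which their rescaled counting measures on $V$ converge to densities $f_i$ on $[-15,15]$. By the ergodic theorem, $\sum_if_i=\theta$.

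If $0\le f\le\theta$ and $f$ is not a.e. equal to $0$ or a.e. equal to $\theta$, then
$$\iint_{|u-v|<1/k}\frac{f(u)(\theta-f(v))}{|u-v|^2}\,du\,dv=\infty.$$
This is clear for constant $f$. For nonconstant $f$ we have $\int|f(u+t)-f(u)|\,du\ge c_ft$ for small $t$, and the symmetrised numerator is at least $\theta|f(u)-f(v)|$.

Apply this to partial sums of the $f_i$. Across every bipartition of the clusters with $f_i\ne0$, the expected number of edges with length in $(L,s/k]$ tends to infinity. So these clusters merge with high probability, which gives $G$.

Let $B$ be the set of vertices of $V\setminus G$ whose $\omega_{s/k}$-cluster has diameter above $\sqrt s$. Then $|B|=o(s)$. With high probability, no edge longer than $s/k$ touches $B$, and no two such edges have endpoints in $W$ within $\sqrt s$ of each other.

Suppose that an $s$-live vertex of $[-10s,10s]$ is not connected to $G$ in $\omega_s|_W$. Then $V\setminus G$ contains a simple $\omega_s$-path of diameter above $3s$. If this path used an edge longer than $s/k$, its diameter would be at most $s+2\sqrt s$. So it lies in $\omega_{s/k}$, and it crosses one of the intervals $[js,(j+1)s]\subset V$.

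Let $\Gamma$ be the cluster in $\omega_{s/k}|_W$ of an independent uniform vertex of $V$. Given a typical configuration, $\Gamma=G$ with probability $\theta-o(1)$. Given $\Gamma$, the edges in $H=V\setminus\Gamma$ are unconditioned. If $\Gamma=G$, every vertex to the right of $js$ that is connected in $\omega_{s/k}|_H$ to $(-\infty,js]$ lies in $B$ or within $\sqrt s$ of $js$. Lemma 1 now gives $\limsup q(s)\le C/(\theta k)$, and $k$ is arbitrary. ∎

## 3. One-step estimates and the jump

At scale $s$, call an edge *long* if it is longer than $s$. An *$s$-relay* is a small cluster of $\omega_s$ touched by at least two long edges. A small cluster $D$ is a relay with conditional probability at most $C(|D|/s)^2$. So the expected number of relays meeting an interval of length $\Lambda s$ is at most $C\Lambda m(s)$.

A *zone* is an interval of length $100s$. An interval $\Omega$ is *$s$-clean outside* some zones if the rest of $\Omega$ contains no $s$-bad site and meets no $s$-relay. The $s$-live vertices in one component of the rest form a *piece*. By goodness, a piece has gaps of size $O(s)$, and any two of its vertices are connected in $\omega_s$ within $O(s)$ of the interval between them.

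**Lemma 3.** Let $S\ge1000s$, and let $\Omega$ be $s$-clean outside at most one zone $Z$. Every simple $\omega_S$-path in $\Omega$ whose interior vertices avoid the pieces has diameter less than $3S$. Consequently, at distance at least $30S$ from the ends of $\Omega$:

1. Every $S$-live vertex is connected in $\omega_S$ to a piece, within distance $4S$.
2. If the two pieces are connected in $\omega_S$, they are connected within distance $3S$ of $Z$.
3. A site can be $S$-bad only if $Z$ is within $15S$ of it and the two pieces are not connected in $\omega_S$.

*Proof.* Cut the path at its long edges. A segment between two long edges lies in a big cluster or a relay, so it lies in $Z$. The first and last segments lie in a small cluster or, apart from the ends of the path, in $Z$. The diameter is thus at most $2S+400s$.

An $S$-live vertex belongs to a connected set of diameter in $(3S,4S]$, which gives 1. For 2, take a shortest path between the pieces. Statement 3 follows from 1 and 2. ∎

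In the next two lemmas $\kappa=\beta\vartheta(s)^2$. If $\mu=2\beta J$ on $[s,S]$, we may take $\kappa=2\beta\vartheta(s)^2$ instead.

**Lemma 4.** Let $100s\le g\le S$. The probability that no edge of $\omega_S$ joins an $s$-live $u<-g$ to an $s$-live $v>g$ is at most $C(g/S)^\kappa$.

*Proof.* Given $\omega_s$, the number of such edges is Poisson with some mean $X$, and $\mathbb EX\ge\kappa\log(S/g)-C$. Resampling the edges of $\omega_s$ whose left endpoint lies in the $j$th block of length $s$ changes $X$ by at most $C/(1+|j|)$. The exponential-moment form of McDiarmid's inequality gives $\mathbb Ee^{-X}\le Ce^{-\mathbb EX}$. ∎

For $1\le n\le s$, let $T_s$ be the event that $0$ and $n$ lie in different clusters of $\omega|_{[-s,s]}$, each touched by an edge leaving $[-s,s]$. These events decrease in $s$. Put $p_n(s)=s\,\mathbb P(T_s)$.

A Poisson variable conditioned to be positive is dominated by one plus an unconditioned copy (see [GH]). This gives the following principle, which also holds for the event that $0$ is connected to the outside of $[-s,s]$.

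**(P)** *Given $T_s$ and $\omega|_{[-s,s]}$, the edges not touching $[-s,s]$ keep their law. The edges leaving $[-s,s]$ are independent of these, and are dominated by an unconditioned copy plus two independent extra edges. An extra edge ends at a given $v$ with $|v|\ge2s$ with probability at most $Cs/v^2$.*

**Lemma 5.** Let $S=\Lambda s$ with $\Lambda\ge10^8$, and write $q=q(s)$, $m=m(s)$. With $C$ independent of $\Lambda$,
$$q(S)\le C\Lambda^{1-\kappa}q+C\Lambda^2(q^2+m),\tag{3}$$
$$m(S)\le C\Lambda^{-1/2}m+C\Lambda^2(q+m)^2,\tag{4}$$
$$p_n(S)\le C\big(1+\Lambda^{1-\kappa}+\Lambda^2(q+m)\big)p_n(s),\qquad p_n(30n)\le Cn\,(q(n)+m(n)).\tag{5}$$
Moreover, for all $s'\ge s$,
$$\mathbb P(0\text{ is live at exactly one of the scales }s,s')\le C(s'/s)(m(s)+m(s')).\tag{6}$$

*Proof of (3).* Except with probability $C\Lambda^2(q^2+m)$, the interval $[-60S,60S]$ meets no relay and contains no two bad sites more than $40s$ apart. It is then clean outside at most one zone, centred at a bad site. If $0$ is $S$-bad, Lemma 3 shows that this zone exists and that no edge of $\omega_S$ joins the two pieces. Sum over the $O(\Lambda)$ possible centres and apply Lemma 4 with $g=100s$. The event in that lemma is independent of the badness of the centre.

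*Proof of (4).* Call an $\omega_s$-cluster *narrow* if its diameter is at most $200s$. Except with probability $C\Lambda^2q^2$, the bad sites of $[-400S,400S]$ lie in one zone. A non-narrow cluster then contains a live vertex outside the zone, so it extends to an end of this interval. Hence $\operatorname{diam}\mathcal C_S(0)\le200S$ forces $\mathcal C_S(0)$ to be a union of narrow clusters.

If no long edge touches $D_0=\mathcal C_s(0)$, the contribution to $m(S)$ is at most $m/\Lambda$. The probability that $D_0$ is narrow and touched is at most $Cm$. So the case $\mathcal C_S(0)\subset[-\sqrt\Lambda s,\sqrt\Lambda s]$ contributes at most $C\Lambda^{-1/2}m$.

Otherwise a chain of distinct narrow clusters $D_0,\dots,D_j$, linked by long edges, leaves this interval. There are two possibilities.

- If $D_0,\dots,D_{j-1}$ all meet $[-800s,800s]$, then the last link touches $[-1000s,1000s]$ and is longer than $\sqrt\Lambda s/2$. Jointly with $D_0$ being narrow and touched, this has probability at most $C\Lambda^{-1/2}m$.
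- Otherwise some narrow $D$ outside $[-800s,800s]$ is touched by two long edges while $D_0$ is touched by one. Given $\omega_s$, this has probability at most $C|D_0||D|^2/s^3$, whether or not one edge serves both. Summing over $D$ and using independence gives $C\Lambda m^2$.

*Proof of (5).* Let $Z=[-50s,50s]$. Suppose that $[-2S,2S]$ is clean outside $Z$, that an edge of $\omega_{S/2}$ joins the pieces, and that no edge longer than $S/2$ touches $Z$. Follow a simple path from $0$ or $n$ to the outside of $[-S,S]$. As in Lemma 3, every long edge that it takes before reaching a piece starts in $Z$. So it reaches a piece inside $[-0.7S,0.7S]$, and $T_S$ fails.

By (P) and Lemma 4, given $T_s$ the three suppositions fail with probabilities at most $C\Lambda(q+m)$, $C\Lambda^{-\kappa}$ and $C/\Lambda$. This proves the first bound. For the second, $T_{30n}$ requires that $0$ is $n$-bad, or that $0$ or $n$ has a small $\omega_n$-cluster touched by a longer edge.

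*Proof of (6).* A small cluster must gain an edge to become big. A vertex that is $s$-live and $s'$-dead has $3s<\operatorname{diam}\mathcal C_{s'}(0)\le3s'$. ∎

For $w=q+\Lambda^{-2}\sqrt m$, the bounds (3) and (4) combine to give
$$w(\Lambda s)\le\big(C\Lambda^{1-\kappa}+C\Lambda^{-1/4}+C_\Lambda w(s)\big)\,w(s).\tag{7}$$

**Proof of (A).** Suppose that $\beta_c\theta_c^2>\kappa_0>1$. Choose $\Lambda$ so that the factor in (7) is at most $1/2$ whenever $\kappa\ge\kappa_0$ and $w(s)$ is small.

By Lemma 2, at $\beta_c$ we can choose $s$ with $w(s)$ and $|\vartheta(s)-\theta_c|$ as small as we wish. These are local quantities, so the same holds for some $\beta<\beta_c$. By induction using (6) and (7), we have $w(\Lambda^js)\le2^{-j}w(s)$ and $\beta\vartheta(\Lambda^js)^2\ge\kappa_0$ for all $j$. Thus $\theta(\beta)>0$, a contradiction. The reverse inequality is that of [AN]. ∎

## 4. Cuts

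Let $\alpha(s)=\mathbb P(\mathcal C(0)\not\subset[-3s,3s])$. It decreases to $\theta(\beta)$, and $\alpha(s)\le\vartheta(s)+Cm(s)$. Let $d(s)>0$ be the probability that no $\omega_s$-path crosses $[-10s,10s]$. Clearly $d(s)\le Cq(s)$.

**Lemma 6.**

(a) At $\beta_c$, we have $\limsup_s s^\gamma q(s)=\infty$ for every $\gamma>0$.

(b) If $\beta\alpha(L)^2\le1-\varepsilon$ and $d(L)\ge\varepsilon$, then $\chi\le L(\log L)^{C(\varepsilon)}$.

*Proof.* Let $S=\Lambda s$. Take $\asymp\Lambda$ integers $i\in[-S,S]$ at mutual distance at least $100s$, and put $Z_i=[i-50s,i+50s]$. Let $D_i$ be the event that no $\omega_s$-path crosses $[i-10s,i+10s]$.

Call an endpoint of an edge *active* if, without that edge, it is connected to distance more than $3s$. Let $E_i$ be the event that no edge with length in $(s,S]$ touches $Z_i$, or passes over $Z_i$ with both endpoints active. Then $D_i$ and $E_i$ are independent, and together they prevent an $\omega_S$-crossing of $[-10S,10S]$.

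By the Mecke formula, a pair at distance $k>100s$ carries an edge with both endpoints active with probability at most $\mu(k)(\alpha(s)^2+Cs^2/k^2)$. Harris's inequality gives $\mathbb P(E_i)\ge c\Lambda^{-\beta\alpha(s)^2}$.

If $d(s)$ is small in terms of $\Lambda$, sum over $i$ the probability that $D_i\cap E_i$ occurs and no other $D_{i'}$ does. Otherwise use a single $i$. This yields
$$d(\Lambda s)\ge\min\{c\Lambda^{1-\beta\alpha(s)^2}d(s),\ c_\Lambda\}.$$
By (A), $\beta_c\alpha(s)^2\to1$. Taking $\Lambda$ and then $s$ large proves (a).

In (b), let the constants depend on $\varepsilon$. For a suitable $\Lambda$, the recursion gives $d(s)\ge c$ at all scales $s=\Lambda^jL$. At such a scale, condition on $0$ being connected to the outside of $I=[-3\delta s,3\delta s]$. By (P), an edge longer than $s$ touches $I$ with probability at most $C\delta$. Independently, with probability at least $c$, neither of $\pm[20s,40s]$ is crossed in $\omega_s$ and no edge longer than $s$ that avoids $I$ touches $[-41s,41s]$.

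Hence $\alpha(14s)\le(1-c+C\delta)\,\alpha(\delta s)$. Fixing a small $\delta$ and iterating gives $\alpha(R)\le C(L/R)^c$. For the interval $[-R,R]$, the sum in (1) is then at most $C(L/R)^c\log R$. Take $R=L(\log L)^C$. ∎

## 5. The response to one edge

Write $l=\log L$, and let primes denote right derivatives in $l$. Put $\varphi(a)=1-e^{-a}$ and $a=|\mathcal C_L(0)|/L$. Define
$$\theta_L=1-\mathbb E\frac{e^{-a}\varphi(a)}a,\qquad\rho=\mathbb E\frac{\varphi(a)^2}a,\qquad x=\beta\theta_L^2-1,\qquad y=\frac\rho e.$$
Roughly, $\theta_L$ is the density of vertices in large clusters, and $\rho/L$ is the number of large clusters per unit length. For $h\in\{1,2\}$,
$$F_h:=1-\mathbb E\frac{\varphi(ha)}{ha}=\theta_L-\rho/h.$$

Fix $n\le L$. Put $A=\mathcal C_L(0)$, $B=\mathcal C_L(n)$, $b=|B|/L$ and $G_h=\varphi(ha)\varphi(hb)1_{A\ne B}$. Merging $A$ and $B$ lowers the sum of $\varphi(h|\mathcal C|/L)$ over clusters by $G_h$. Hence the derivative of $F_h$ with respect to the mean number of $\omega_L$-edges between vertices at distance $n$ is
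$$I_h=(L/h)\,\mathbb EG_h.$$
The corresponding derivatives of $\theta_L$ and $-\rho$ are
$$M=L\,\mathbb E[G_2-G_1],\qquad Y=L\,\mathbb E[2G_1-G_2].$$
Thus $hI_h=hM+Y$, $0\le M\le3I_1$ and $|Y|\le2I_1$. All differentiations here are justified because the clusters of the finite-range model $\omega_L$ have exponential tails, locally uniformly in the parameters.

**Lemma 7.** If $q(L)\le1/2$, then $\rho+|F_h'|+I_h/L\le C(q(L)+m(L))$.

*Proof.* If $A\ne B$ are both big, then $0$ is $L$-bad. This bounds $I_h$.

By translation invariance, $\rho=L\,\mathbb E[\varphi(a)^2;\ \max\mathcal C_L(0)=0]$. Clusters of diameter at most $200L$ contribute at most $m(L)$ to $\rho$. A wider cluster can have its maximum in $[0,L)$ only if $0$ is bad. Let $-kL$ be the first good site to the left of $-50L$. Then $k$ has a geometric tail and is independent of the badness of $0$. At most one of the wide clusters reaches that site, so their total weight $\sum\varphi(|\mathcal C|/L)^2$ is at most $k+3$. This bounds $\rho$.

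Finally $F_h'=L\mu(\lfloor L\rfloor)I_h+\mathbb E[e^{-ha}-\varphi(ha)/(ha)]$, with $n=\lfloor L\rfloor$, and the last term is $O(\rho)$. ∎

The next proposition is the core of the paper.

**Proposition 8.** There are constants $N\ge6$, $c_0\in(0,1/2)$ and $\eta_0>0$ with the following property. Let $L^{-1/(10N)}\le\eta\le\eta_0$ and $r=\eta^NL$. Suppose that $\mu(k)=\beta J(k)$ for $k\ge r/2$, and that
$$q(s)+\sqrt{m(s)}\le\eta,\qquad|\beta\vartheta(s)^2-1|\le\tfrac1{10}\qquad(r\le s\le L).$$

(a) Both $\theta_L$ and $\mathbb P(|\mathcal C(0)|\ge L)$ equal $\vartheta(L)+O(\eta^{3/2})$. Moreover $q(L)\le C\rho+C\eta^{1+c_0}$ and $\rho\le Cd(L)+C\eta^{1+c_0}$.

(b) Let $n\le r$, $p^*=\sup_{r\le s\le L/3}p_n(s)$ and $E=(\eta^{1+c_0}+|x|\eta)p^*$. Then
$$M'=\frac{2\theta_L\rho}{e^2}Y+O(E),\qquad Y'=-xY-\frac{2\rho}eY+2\beta\theta_L\rho M+O(E),\tag{8}$$
$$p_n(L/3)\le CI_1+C\eta^{c_0}p^*.\tag{9}$$

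*Proof.* The constant $N$ is chosen in Step 5. Put $\vartheta=\vartheta(r)$, $K=\beta\vartheta^2$, and
$$\xi=\eta^{1/10}L,\quad\ell=\lfloor\eta^{1/1000}L\rfloor,\quad\Lambda=L/\ell,\quad\sigma=\Lambda^{1/4}\ell,\quad\varepsilon=\Lambda\xi/\ell.$$
Thus $r\ll\xi\ll\ell\ll\sigma\ll L$. Let $\Omega=[-\Lambda L,\Lambda L]$ and $Z_0=[-50\xi,50\xi]$. A quantity is *negligible* if it is $O(\eta^{1+c}p^*)$.

**Step 0: the exact derivative.** Fix $h\in\{1,2\}$. Let $\Delta_u$ denote the change caused by adding the edge $\{u,u+\lfloor L\rfloor\}$. Then $hM'+Y'+xY=L\,\mathbb EH$, where
$$H=(1-a\partial_a-b\partial_b)G_h+x(2G_1-G_2)+L\mu(\lfloor L\rfloor)\sum_u\Delta_uG_h.\tag{10}$$
Here $L\mu(\lfloor L\rfloor)=\beta/L+O(L^{-2})$. Each pair $\{u,u+\lfloor L\rfloor\}$ joining $A$ to $B$ contributes $O(G_1/L)$. All other terms together are $O(G_1)$.

Let $\Xi$ be the largest $k$ such that all $L$-sites in $[0,kL]$, or all those in $[-kL,0]$, are bad, with $\Xi=0$ if there is none. If a pair joining $A$ to $B\neq A$ lies more than $10L$ from $0$, then all $L$-sites between it and $0$ are bad. Therefore $|H|\le C(1+\Xi)G_1$.

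A *pin* at $u$ is an edge longer than $L$ with left endpoint $u$. The numbers of pins at the vertices are independent Poisson variables of mean $\asymp1/L$, independent of $\omega_L$. Let $T$ be the event that $A\ne B$ and both carry a pin. Then
$$G_1\le C\,\mathbb P(T\mid\omega_L),\qquad T\subset T_{L/3},\qquad I_1\le Cp_n(L/3).\tag{11}$$
These three facts hold for every $n\le L/3$.

**Step 1: an exceptional event.** Let $\lambda_u$ be the indicator that $u$ is $r$-live. For $r\le s\le L$, call $u$ *$s$-odd* if it is $r$-live but not $s$-live, or if it is $r$-dead and $\mathcal C_L(u)\ne\mathcal C_r(u)$. By (6),
$$\mathbb P(u\text{ is $s$-odd})\le C\eta^2\log(1/\eta).\tag{12}$$
By (P), this also holds given $T_{s'}$ when $s'\ge r$ and $|u|\ge2s'+4s$.

Let $\mathcal X$ be the union of the following events.

1. The set $\Omega\setminus Z_0$ meets a $\xi$-relay, or contains two $\xi$-bad sites more than $40\xi$ apart.
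2. The set $\Omega\setminus Z_0$ contains more than $\xi$ vertices that are $\xi$-odd.
3. For some interval $I\subset\Omega$, one of $\sum_{u\in I}(\lambda_u-\vartheta)$ and $\sum_{u\in I}(\lambda_u\lambda_{u+\lfloor L\rfloor}-\vartheta^2)$ exceeds $\eta^2L$ in absolute value.
4. $\Xi\ge50(N+6)$.

Given $T_\xi$, the first two events have probability at most $C(\Lambda L/\xi)^2\eta^2$, by (P) and (12). Given $T_r$, the third has probability at most $e^{-1/\eta}$, by finite-range dependence and Hoeffding's inequality. Also $\mathbb P(\Xi\ge k\mid T_r)\le2\eta^{k/50-2}$. Given $\omega_L$, both $T$ and $\mathcal X$ are increasing. So (11) and Harris's inequality give
$$L\,\mathbb P(T_\xi\cap\mathcal X)+L\,\mathbb E[|H|;\mathcal X]\le\eta^{1.6}p^*.\tag{13}$$

Off $\mathcal X$, the interval $\Omega$ is $\xi$-clean outside $Z_0$ and at most one further zone. From now on, zones and pieces refer to scale $\xi$. In Steps 2–4 the relevant zones lie in $\frac23\Omega$ and are at least $\sigma/2$ apart. The following then hold.

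**(G1)** Piece vertices have density $\vartheta$, and pairs of them at distance $\lfloor L\rfloor$ have density $\vartheta^2$, with counting error $O(\xi)$ in every interval. All but $O(\xi)$ of the other vertices of $\Omega$ have $\omega_L$-clusters of diameter at most $3r$. By Lemma 3, a cluster meeting $\frac23\Omega$ cannot leave $\Omega$ without containing an outermost piece. In particular, such a cluster has size $O(\xi)$ if it contains no piece.

**(G2)** Given $\omega_\ell$, an edge longer than $\ell$ touches a zone with probability $O(\xi/\ell)$. If none does, then the pieces are joined in $\omega_L$ only through $\omega_\ell$ and through direct edges. Indeed, as in Lemma 3, on a simple path between pieces with interior avoiding the pieces, every edge longer than $\xi$ is direct or touches a zone.

**(G3)** Given an $\omega_\ell$ compatible with $\mathcal X^c$, the numbers of direct edges with length in $(\ell,L]$ are independent Poisson variables. With one zone, the mean is $K\log\Lambda+O(\varepsilon)$. With two zones at distance $tL$, the mean is $K\log(\Lambda/g(t))+O(\varepsilon)$ for adjacent pieces and $K\log g(t)+O(\varepsilon)$ for the outer pair, where
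$$g(t)=e^{t-1}/t\quad(t\le1),\qquad g(t)=1\quad(t\ge1).$$
To see this, replace the pieces by the constant density $\vartheta$. By (G1) and summation by parts, this costs $O(\xi/\ell^2)$ for each of $O(L)$ vertices. Then use $\int_0^1(v-t)_+v^{-2}\,dv=\log g(t)$.

**Step 2: kinks, and the proof of (a).** A zone is a *kink* if its two adjacent pieces are not connected in $\omega_\ell$. Call $z$ a *mark* if it is the rightmost vertex connected in $\omega_\ell$ to $(-\infty,z-5\ell]$. This depends only on the edges of $\omega_\ell$ that touch $(z-5\ell,z]$. By Lemma 3, in a region that is clean outside one zone, there is exactly one mark if the zone is a kink and none otherwise. The mark lies within $4\ell$ of the zone.

Let $\varrho$ be the probability that a block $[j\ell,(j+1)\ell)$ contains a mark. Then $\varrho\le q(\ell)\le\eta$. Put $\rho_0=\varrho\Lambda^{1-K}$.

In this step only, define $\mathcal X$ with $Z_0$ empty. Its unconditional probability is at most $\eta^{1.7}$. Off $\mathcal X$, if $0$ is $L$-live then $a\ge c\Lambda$, by Lemma 3 and (G1). Small clusters cause errors $O(m(L))$. This proves the first sentence of (a), and shows that $x=K-1+O(\eta^{3/2})$.

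Now sum $\varphi(|\mathcal C|/L)^2$ over the $\omega_L$-clusters of diameter above $200L$ whose maximum lies in $\frac12\Omega$. The expectation is $\Lambda(\rho+O(\eta^2))$. By the weight bound in the proof of Lemma 7, $\mathcal X$ contributes $O(\Lambda\eta^{1.6})$.

Off $\mathcal X$, such a cluster corresponds to a kink whose pieces remain unconnected in $\omega_L$. Its maximum is within $4L$ of the kink, and its weight is $1-O(e^{-c\Lambda})$. By (G2) and (G3), a kink survives in this sense with conditional probability $\Lambda^{-K}+O(\varepsilon)$. Summing over $\Lambda^2+O(\Lambda)$ blocks gives
$$\rho=\rho_0+O(\eta^{1+c}).\tag{14}$$

Off $\mathcal X$, Lemma 3 shows that $0$ is $L$-bad only if a kink within $15L$ survives. It also shows that a surviving kink in $[-L,L]$ prevents a crossing of $[-10L,10L]$. This proves the rest of (a).

**Step 3: the centre.** Let $A_\ell$ and $B_\ell$ be the clusters of $0$ and $n$ in $\omega_\ell|_{[-10\ell,10\ell]}$. If they coincide then $H=0$. Otherwise exactly one of the following occurs.

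- $\mathcal Y$: both have diameter above $3\ell$.
- $\mathcal M$: exactly one does, and an edge of $\omega_\ell$ joins a $\xi$-live $u<-100\xi$ to a $\xi$-live $v>100\xi$. By symmetry we then call the small cluster $B_\ell$.
- $\mathcal A$: neither of these.

Put $Y_0=L\,\mathbb P(\mathcal Y)\Lambda^{-K}$ and $M_0=\mathbb E[|B_\ell|;\mathcal M]$. The event $T_{\ell/3}$ holds on $\mathcal Y$. It also holds on $\mathcal M$ if an edge longer than $\ell$ touches $B_\ell$. Therefore
$$\ell\,\mathbb P(\mathcal Y)+M_0\le Cp^*,\qquad L\,\mathbb P(\mathcal Y\cap\mathcal X)+\mathbb E[|B_\ell|;\mathcal M\cap\mathcal X]\le C\eta^{1.6}p^*.\tag{15}$$
The second bound uses pins and Harris's inequality as in (13). It allows us to insert or remove the indicator of $\mathcal X^c$ in the main terms below.

Suppose that $T_{L/3}$ holds and $[-20\ell,20\ell]$ is clean outside $Z_0$. Each small cluster among $A_\ell,B_\ell$ is touched by an edge longer than $\ell$. This happens inside $Z_0$, since otherwise there would be a relay. On $\mathcal A$, then, either two such edges touch $Z_0$, or one does and the edge required by $\mathcal M$ is absent. By (P) and Lemma 4, this has probability at most
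$$C\,\mathbb P(T_\xi)(\xi/\ell)^{1.9}\le\eta^{0.08}p^*/L.\tag{16}$$
The bounding event is independent of marks at distance at least $\sigma/2$ from $0$.

We now evaluate $hI_h=L\,\mathbb EG_h$ up to $O(\eta^cp^*)$. We may discard $\mathcal X$. We may also discard any further zone, at cost $CL\,\mathbb P(T_\xi)\,\eta\Lambda L/\xi$, and then discard $\mathcal A$.

On $\mathcal Y$, the conditional mean of $G_h$ is $\Lambda^{-K}+O(\varepsilon)$. On $\mathcal M$, the cluster $A$ contains both pieces and $|B_\ell|=O(\xi)$. With conditional probability $1-O(|B_\ell|/\ell)$ we have $B=B_\ell$ and $G_h=(1+O(\varepsilon))h|B_\ell|/L$. In all cases $G_h=O(\xi/L)$. Thus $hI_h=hM_0+Y_0+O(\eta^cp^*)$ for $h=1,2$, that is,
$$M=M_0+O(\eta^cp^*),\qquad Y=Y_0+O(\eta^cp^*).\tag{17}$$

After the same discards, $T_{L/3}\cap\mathcal Y$ requires that no edge of $\omega_{L/6}$ joins the pieces. Also, $T_{L/3}\cap\mathcal M$ requires an edge longer than $L/6$ to touch $B_\ell$, since a shorter one ends in a piece or in a small $\xi$-cluster that is not a relay. Hence $p_n(L/3)\le C(Y_0+M_0)+C\eta^cp^*$, which gives (9).

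**Step 4: one distant kink.** Let $\mathcal J=\{j:\sigma\le|j|\ell\le\Lambda L/2\}$. Off $\mathcal X$, at most one block $j\in\mathcal J$ is marked. We compute the contribution of these events to $L\,\mathbb EH$.

The mark is independent of $\omega_\ell|_{[-10\ell,10\ell]}$. By (16), $\mathcal A$ contributes $O(\Lambda^2\eta^{1.08}p^*)$, which is negligible. The kink lies at distance $tL$ from $0$, where $t=|j|/\Lambda+O(1/\Lambda)$. Let $P_2$ be the piece between $Z_0$ and the kink, $P_1$ the piece beyond $Z_0$, and $P_3$ the piece beyond the kink.

*The event $\mathcal Y$.* By symmetry take $A\supset P_1$ and $B\supset P_2$. Put $f(t)=\varphi(h\vartheta t)$, $\bar t=\min(t,1)$ and
$$H_0=f-tf'+(K-1)\varphi(\vartheta t)^2,$$
where in this step primes denote $d/dt$. By (10) and (G1)–(G3), the outcomes with $A\ne B$ are as follows, up to errors $O(\varepsilon)$.

| Pieces joined in $\omega_L$ | Conditional probability | $H$ |
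|---|---|---|
| only $P_2,P_3$ | at most $1$ | $1+x-K\approx0$ |
| none | $\Lambda^{-2K}g^K$ | $H_0-K\bar tf+K\bar t(1-f)$ |
| only $P_1,P_3$ | $\Lambda^{-2K}(g^{2K}-g^K)$ | $H_0-2K\bar tf$ |

So the conditional mean of $H$ is $\Lambda^{-2K}\Phi(t)+O(\varepsilon)$, where
$$\Phi=g^{2K}(H_0-2K\bar tf)+K\bar tg^K.$$
Since $|K-1|\le1/10$, we have $|\Phi|+t|\Phi'|\le Ct^{-1/5}e^{-ct}$, and $\int\Phi$ is Lipschitz in $K$. At $K=1$, the identity $tg'=(\bar t-1)g$ gives
$$\Phi=(tg-tg^2f)',\qquad\int_0^\infty\Phi\,dt=\frac{h\vartheta}{e^2}-\frac1e.$$

The sum of $\Phi(t)$ over $j\in\mathcal J$ equals $2\Lambda(\int\Phi+O(\Lambda^{-3/5}))$. The errors $O(\varepsilon)$ add up to $O(\Lambda^3\varepsilon\eta p^*)$, which is negligible. Up to negligible terms, $\mathcal Y$ therefore contributes
$$2\rho_0Y_0\Big(\frac{h\vartheta}{e^2}-\frac1e+O(|K-1|)\Big).\tag{18}$$

*The event $\mathcal M$.* Here $A\supset P_1\cup P_2$. Suppose first that $B\ne B_\ell$, which has conditional probability $O(|B_\ell|/\ell)$. Then $B=A$, or $B\supset P_3$, or $|B|=O(\xi)$. In each case $H=O(\varepsilon)$; the second case is as in the first row of the table. The total is negligible.

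Suppose next that $B=B_\ell$. Then (10) gives
$$H=\frac\beta L\,\#\{(u,\pm):u\in B,\ u\pm\lfloor L\rfloor\text{ is in the cluster of }P_3\}\;1_{P_3\not\subset A}+O(\varepsilon b).$$
The indicator has conditional mean $\Lambda^{-K}+O(\varepsilon)$. So the $O(1)$ blocks within $20\ell$ of $\pm L$ contribute negligibly. By (12) and independence from the centre, so do the vertices $u\pm\lfloor L\rfloor$ that are $\xi$-odd.

In the remaining cases, $u\pm\lfloor L\rfloor$ is counted exactly when it is $\xi$-live and the marked block lies between it and $0$. Its liveness, the mark and the centre are independent. For each sign there are $\Lambda(1+O(\Lambda^{-3/4}))$ such blocks. Up to negligible terms, $\mathcal M$ therefore contributes
$$2\beta\vartheta\rho_0M_0.\tag{19}$$

**Step 5: no distant kink.** Suppose that $\mathcal X$ fails, that $A\neq B$, and that no block $j\in\mathcal J$ is marked. We show that the contribution to $L\,\mathbb EH$ is negligible.

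By Lemma 3, there is no $\ell$-bad site in $\pm[2\sigma,\Lambda L/3]$. Let $W_\pm$ be the sets of $\ell$-live vertices in these two intervals. Each lies in one $\omega_\ell$-cluster and has at least $c\Lambda L$ elements.

Consider the scales $s=2^{-k}\ell\ge r$. Call $s<\ell$ *faulty* if some $s$-bad site $i$ has $400s\le|i|\le4000s$. Call $\ell$ faulty if some $\ell$-bad site has $400\ell\le|i|\le2\sigma$. The probability that some scale is faulty is at most $C\eta\Lambda^{1/4}$.

The *core* is $[-2000r,2000r]$. A vertex outside it is *inner* if $|u|\le2\sigma$, and *outer* if $2\sigma<|u|\le\Lambda L/4$. For such $u$, let $s(u)$ be the largest of our scales that is at most $|u|/1000$. Call $u$ *stray* if

- it is in the core, or
- it is $s(u)$-odd, or
- it is inner and some scale $s\ge s(u)$ is faulty.

The live vertices of consecutive non-faulty annuli are connected to each other. So a non-stray vertex is either $r$-live and connected to the set $W_\pm$ on its own side, or $r$-dead with an $\omega_L$-cluster of diameter at most $3r$.

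We have $\mathbb P(T_{s(u)})\le p^*/s(u)$ and $\sum_{\text{inner }u}1/s(u)\le C\Lambda^{1/4}$. Faults at scales $s\ge s(u)$ are independent of $T_{s(u)}$. Hence
$$\sum_{\text{inner }u}\mathbb P(T_{s(u)},\ u\text{ stray})\le C\eta\Lambda^{1/2}p^*.\tag{20}$$
Also
$$\sum_{\text{inner or outer }u}\mathbb P(T_{s(u)})\,\eta^2\log(1/\eta)\quad\text{is negligible.}\tag{21}$$

If $W_-$ and $W_+$ are not connected in $\omega_L$, then the following event $\mathcal N$ occurs: no edge of $\omega_L$ joins an $\ell$-live $u<-3\sigma$ to an $\ell$-live $v>3\sigma$. Lemma 4 gives $\mathbb P(\mathcal N)\le C\Lambda^{-2/3}$. The event $\mathcal N$ is independent of the faults and of each event in (20). Note that (20) multiplied by $\Lambda^{-2/3}$ is negligible.

*Case 1: each of $A,B$ contains one of $W_\pm$.* Since $\Xi$ is bounded, all pairs $\{u,u+\lfloor L\rfloor\}$ joining $A$ to $B$ lie within $CL$ of $0$. A pair of non-stray vertices joins them exactly when both are $r$-live and they lie on opposite sides of $0$. Thus
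$$|H|\le C\eta^{3/2}+CL^{-1}\#\{\text{stray vertices}\}.$$
Both $T_{L/3}$ and $\mathcal N$ hold, so the contribution is negligible by (12), (20) and (21).

*Case 2: one of them, say $B$, contains neither.* Then $B\subset[-CL,CL]$, since $\Xi$ is bounded, and $B$ consists of stray vertices. The same holds for $A$ if it contains neither set. We claim that
$$|H|\le C\eta^2G_1+\frac CL\varphi(a)\sum_{u\in B}\Big[\varphi(b)+1_{A\text{ contains neither }W_\pm}+1_{W_-\not\leftrightarrow W_+}+1_{u\text{ outer}}+\sum_\pm1_{u\pm\lfloor L\rfloor\text{ is $\ell$-odd}}\Big].$$

Since $|H|\le CG_1$, we may assume that $A\supset W_-\cup W_+$. Then $a\ge c\Lambda$. Apart from edges joining $B$ to a third cluster, all terms of (10) are $O(G_1(\varphi(b)+e^{-c\Lambda}))$. If $u\in B$ is not outer and $u\pm\lfloor L\rfloor$ is not $\ell$-odd, then that third cluster has size $O(r)$. This proves the claim.

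The term $\eta^2G_1$ is negligible. Since $b\le C$, the rest is at most $C$ times the probability, given $\omega_L$, of the following event. The cluster $A$ has a pin, $B$ has a pin at some vertex $u$, and at least one of these holds:

1. A second pin lies at a stray vertex of $A\cup B$.
2. $W_-$ and $W_+$ are not connected in $\omega_L$.
3. The vertex $u$ is outer.
4. One of $u\pm\lfloor L\rfloor$ is $\ell$-odd.

In alternative 1, rename so that $u$ is the farther from $0$ of the two pinned stray vertices. We must bound $L$ times the probability of this event.

Suppose that $u$ is outside the core. Apply the Mecke formula to its pin, which gives a factor $C/L$. After that pin is removed, $u$ is still stray. Also $T_{s(u)}$ still holds, because one cluster contains $u$ and the other has a pin. Outer $u$, and inner $u$ with alternative 4, are covered by (12) and (21). For inner $u$, alternative 1 requires another pin in $[-2\sigma,2\sigma]$, which by (P) costs a further factor $C\sigma/L\le C\Lambda^{-2/3}$. Alternative 2 requires $\mathcal N$. Both are negligible by (20) and (21).

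Suppose that $u$ is in the core. By (P), the event that $T_r$ holds and the core carries a pin has probability at most $Cp^*/L$. Alternative 1 costs a further factor $Cr/L$, and alternative 4 costs $C\eta^2\log(1/\eta)$.

For alternative 2, consider at each scale $s=4^{-k}\ell\ge r$ the event that an edge joins an $s$-live vertex of $[1000s,2000s]$ to one of $[-2000s,-1000s]$. These events are independent, and each has probability at least a constant that does not depend on $N$. Fix $N$ so large that they all fail with probability at most $\eta^2$. If one occurs and no scale is faulty, then $W_-$ and $W_+$ are connected. These events, the faults and $\mathcal N$ are independent of $T_r$ and of the pins. So alternative 2 costs a factor at most $\eta^2+C\eta\Lambda^{1/4-2/3}$. All these contributions are negligible.

**Conclusion.** Up to negligible terms, $hM'+Y'+xY$ is the sum of (18) and (19). Substitute (14), (17) and $\vartheta=\theta_L+O(\eta^{3/2})$, and use $\rho\le C\eta$ and $|M|+|Y|\le Cp^*$. Comparing $h=1$ and $h=2$ gives (8). ∎

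## 6. The flow equations

The equations (8) are the linearisation of a flow for $(\theta_L,\rho)$. We recover that flow by adding short edges until the kinks disappear, and integrating (8) along the way.

Fix $\gamma>0$ so small that $\iota:=5\gamma(2N+30)\le c_0/20$. Then fix a large $\Lambda_0$, and put
$$w=q+\Lambda_0^{-2}\sqrt m,\qquad\zeta(L)=\sup_{1\le s\le L}(s/L)^\gamma w(s).$$
Since $q(1)=1$, we have $\zeta(L)\ge L^{-\gamma}$. By (5) and (7), if $w(s)$ is small and $\beta\vartheta(s)^2\ge1-2\gamma$, then
$$w(\Lambda_0s)\le\Lambda_0^{3\gamma}w(s),\qquad p_n(\Lambda_0s)\le\Lambda_0^{3\gamma}p_n(s).\tag{22}$$
If moreover $\mu=2\beta J$ on $[s,\Lambda_0s]$, then $w(\Lambda_0s)\le\Lambda_0^{-1/5}w(s)$.

**Lemma 9.** Let $\mu=\beta J$. Suppose that $\zeta=\zeta(L)$ is small enough and that $|\beta\vartheta(L)^2-1|\le\gamma$. Then Proposition 8 applies with $\eta=\zeta^{1-\iota}$. Moreover, both
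$$R_1=\theta_L'+\theta_L\rho^2/e^2\qquad\text{and}\qquad R_2=\rho'+x\rho+\rho^2/e$$
are $O(\zeta^{2+c_0/2}+|x|\zeta^{3/2})$.

*Proof.* Let $r_0=\zeta^{2N+30}L$ and $r_1=\zeta^{2N}L$. For $\nu\in[0,1]$ put $\mu_\nu=\beta J\,(1+\nu1_{(r_0,r_1]})$. Scales $s\le r_0$ are unaffected by $\nu$.

Start from $s\in[r_0/\Lambda_0,r_0]$ and apply (22) and (6) inductively. For all $\nu$ and all $s\in[r_0,L]$, this gives $q(s)+\sqrt{m(s)}\le\eta$. It also shows that $\vartheta(s)$ stays within $\eta^{3/2}$ of the original $\vartheta(L)$. So Proposition 8 applies for every $\nu$, and $x$ varies by $O(\eta^{3/2})$.

For $r_0<n\le r_1$, the bounds (5) and (22) give $p^*\le Cn\eta\zeta^{-\iota}$. Write $M_n,Y_n$ to show the dependence on $n$. Then
$$\partial_\nu R_1=\sum_{r_0<n\le r_1}\beta J(n)\Big[M_n'-\frac{2\theta_L\rho}{e^2}Y_n+\frac{\rho^2}{e^2}M_n\Big],$$
$$\partial_\nu R_2=-\sum_{r_0<n\le r_1}\beta J(n)\Big[Y_n'+xY_n+\frac{2\rho}eY_n-2\beta\theta_L\rho M_n\Big].$$
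By (8), both are $O((\eta^{1+c_0}+|x|\eta)\zeta^{1-3\iota})$, which is within the claimed error.

At $\nu=1$, the quantity $w$ gains a factor $C(r_0/r_1)^{1/5}=C\zeta^6$ across $[r_0,r_1]$. So Lemma 7 gives $R_1,R_2=O(\zeta^6)$ there. Integrate over $\nu$. ∎

Put
$$U=x-y,\qquad V=x+2y,\qquad z=|x|+y.$$

**Proposition 10.** For every small enough $z_0>0$ there are $l_0$ and a neighbourhood of $\beta_c$ such that the following holds for $\beta$ in that neighbourhood. We have $z(l_0)<z_0$. From $l_0$ until the first time $l_*\le\infty$ at which $z=z_0$, Lemma 9 applies, $0<\zeta\le Cy$, and
$$U'=y\,\big(U+O(z^{1+c})\big),\qquad V'=y\,\big({-2V}+O(z^{1+c})\big).\tag{23}$$
At $\beta_c$ we have $l_*=\infty$ and $z\to0$.

*Proof.* Wherever Lemma 9 applies, Proposition 8(a) gives $q(L)\le Cy+\zeta/4$. Also (4) gives $\Lambda_0^{-2}\sqrt{m(L)}\le C\Lambda_0^{\gamma-1/4}\zeta\le\zeta/4$. Hence
$$w(L)\le Cy(L)+\zeta(L)/2.\tag{24}$$

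At $\beta_c$, Lemma 2 and (A) show that Lemma 9 applies for all large $L$ and that $z\to0$. By Lemma 6(a), there are arbitrarily large $L_0=e^{l_0}$ with $w(L_0)\ge\frac34\zeta(L_0)$. Fix a large one. Then $\zeta(L_0)\le Cy(L_0)$ by (24), and by continuity this persists for nearby $\beta$.

As long as Lemma 9 applies, (24) gives
$$L^\gamma\zeta(L)\le C_1\sup_{L_0\le s\le L}s^\gamma y(s).$$
While this supremum is at most $2L^\gamma y(L)$ and $z\le z_0$, we have $\zeta\le2C_1y$. Lemma 9 then gives $|y'|\le\gamma y/2$. So $s^\gamma y(s)$ increases and the supremum equals $L^\gamma y(L)$. By continuity, $\zeta\le C_1y$ throughout.

For small $z_0$, the hypotheses of Lemma 9 then hold with a fixed margin. By (22) and (6) they persist over a further factor $\Lambda_0$ in scale. So the argument continues up to $l_*$.

Lemma 9 now reads $x'=-2y^2+O(yz^{1+c})$ and $y'=-xy-y^2+O(yz^{1+c})$. This is (23). ∎

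## 7. Proof of (B) and (C)

Use the time $\tau$ given by $d\tau=y\,dl$. In this time, (23) is a perturbed linear saddle. Note that $3y=V-U$ and $z\asymp|U|+|V|$.

### The critical trajectory

At $\beta_c$ we have $z>0$, $z\to0$ and $|dz/d\tau|\le Cz$, so $\tau\to\infty$. The cone $|U|\ge|V|$ is invariant and $|U|$ grows in it. Hence $|U|<|V|$ throughout, and $V>0$ because $y>0$.

Now $V$ decreases. Integrating the equation for $U$ back from infinity gives $U=O(V^{1+c})$. Thus $V'\sim-\frac23V^2$, and
$$x\sim y\sim\frac1{2l},\qquad U=O(l^{-1-c}).\tag{25}$$
By (A), $\theta_L-\theta_c\sim\theta_c/(4l)$. Proposition 8(a) now gives (B). ∎

### The derivative in $\beta$

Increase $l_0$ so that at $\beta_c$ we have $V\ll z_0$ and $|U|\le V/4$ for all $l\ge l_0$. For nearby $\beta$, let $l_1(\beta)$ be the first time at which $|U|=V/2$. In this subsection $l_0\le l\le l_1(\beta)$. Then $V'\asymp-V^2$, so $z\asymp y\asymp V\asymp1/l$ uniformly in $\beta$.

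Since $d(U/V)/d\tau=3U/V+O(V^c)$, for $l_0\le\tilde l\le l$ we have
$$\int_{\tilde l}^l|U|\le C\,|U/V|(l)+C\tilde l^{-c}.\tag{26}$$

Put $D_n=2\beta\theta_LM_n+Y_n/e$. This equals $I_1/e+(2\beta\theta_L-1/e)M_n$, so $D_n\asymp I_1$. We have
$$\partial_\beta U=\theta_L^2+\sum_{n\le L}J(n)\min(1,L-n)\,D_n.$$
The equations (8) combine into
$$D_n'=yD_n-UY_n/e+O(E).$$

Put $Q_n=\sqrt V D_n$ and $P_n=\sqrt V\,p_n(L/3)$. Let $P_n^*(l)$ be the supremum of $P_n$ over $[l-N\log l,\,l]$. Note that $(\log\sqrt V)'=-y+O(l^{-1-c})$. Once $l$ exceeds a constant and $L\ge90nl^N$, Proposition 8 applies with $\eta=l^{-1+\iota}$ and gives
$$|Q_n'|\le C|U|Q_n+Cl^{-1-c}P_n^*,\qquad P_n\le CQ_n+Cl^{-c}P_n^*.\tag{27}$$

Before that time, we claim that $Q_n$, and also $P_n$ if $L\ge90n$, are at most
$$k_n:=Cn(\log2n)^{-5/4}.$$
For bounded $n$ this is trivial. For $n\le L\le90n$ it follows from Lemma 7. Otherwise, (5) and (22) give $p_n(L/3)\le C(n/\log n)(L/n)^{3\gamma}$, where $L/n\le C(\log n)^N$ and $3\gamma N\le1/4$. Together with (11), this proves the claim.

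By (26), (27) and Grönwall's inequality, $Q_n$ and $P_n$ remain $O(k_n)$ up to $l_1(\beta)$. For $\tilde l$ large in terms of $n$, it follows that
$$|Q_n(l)-Q_n(\tilde l)|\le Ck_n\big(|U/V|(l)+\tilde l^{-c}\big).$$
We have $\sum_nJ(n)k_n<\infty$, and $Q_n(\tilde l)$ is continuous in $\beta$. So $0\le\sqrt V\,\partial_\beta U\le C$. By dominated convergence, there is a constant $Q_\infty$ such that
$$\sqrt V\,\partial_\beta U\to Q_\infty\quad\text{whenever }\beta\to\beta_c,\ \ l\to\infty,\ \ l\le l_1(\beta),\ \ (U/V)(l)\to0.\tag{28}$$

We claim that $Q_\infty>0$. Otherwise $Q_1\to0$ at $\beta_c$. Put $\bar P(l)=\sup_{\tilde l\ge l}P_1(\tilde l)$. Integrating (27) from infinity and using (25) gives $\bar P(l)\le Cl^{-c}\bar P(l/2)$. So $P_1$, and with it $D_1$, decays faster than every power of $l$.

On the other hand, with positive probability the vertex $1$ is isolated and $0\in\mathcal C_\infty$. Indeed, deleting the edges at $1$ removes only finitely many vertices from $\mathcal C_\infty$, and we can join $0$ to a remaining negative vertex by nearest-neighbour edges. By (2), $I_1\ge cL\varphi(1/L)\ge c$ for $n=1$ and large $L$. This is a contradiction, so $Q_\infty>0$.

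### Leaving the critical trajectory

Let $\beta=\beta_c+t$, where $t\to0$ has either sign. Put $l_t=|t|^{-2/3}/\log(1/|t|)$. For parameters between $\beta_c$ and $\beta$, and as long as none of them has reached $l_1$,
$$|U|\le Cl^{-1-c}+C|t|\sqrt l.$$
Since $|t|\,l_t^{3/2}\to0$, a continuity argument shows that $l_1>l_t$ for all these parameters. It also shows that $U/V\to0$ uniformly as $l\to\infty$ with $l\le l_t$. Hence $V(l_t)\sim3/(2l_t)$ uniformly.

Integrate (28) in $\beta$. Because $l_t^{-1-c}=o(|t|\sqrt{l_t})$, we get $U\sqrt V\sim Q_\infty t$ at time $l_t$. Thus
$$X:=(U^2V)^{1/3}(l_t)\sim\mathfrak a|t|^{2/3},\qquad\mathfrak a:=Q_\infty^{2/3}.$$

Shift $\tau$ so that $|U|=Xe^\tau$ and $V=Xe^{-2\tau}$ at $l_t$. The starting value is then $\tau_0=-\frac12\log\log(1/|t|)+O(1)$. For any fixed $\tau_1$, Grönwall's inequality applied to (23) gives, as long as $\tau\le\tau_1$,
$$U=\operatorname{sgn}(t)Xe^\tau+O(X^{1+c}),\qquad V=Xe^{-2\tau}+O(X^{1+c}).\tag{29}$$

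**The case $t>0$.** Since $3y=V-U>0$, (29) forces $\tau\le o(1)$ at all times. So $l_*=\infty$, the pair $(U,V)$ converges, and $\int^\infty y\,dl<\infty$. Hence $y\to0$, the limiting value of $\tau$ is $o(1)$, and $x\to(1+o(1))X$.

By (2), $\theta_L\to\theta(\beta)$. Therefore $\beta\theta(\beta)^2-1\sim\mathfrak at^{2/3}$. Together with (A), this is the first formula of (C).

**The case $t<0$.** Since $l_t=o(1/X)$, the time $\tau$ reaches $\tau_1$ at
$$l=\frac1X\Big(\int_{-\infty}^{\tau_1}\frac{3\,d\tau}{e^{-2\tau}+e^\tau}+o(1)\Big)=\frac1X\Big(\frac{2\pi}{\sqrt3}+O(e^{-\tau_1})+o(1)\Big).$$
For $\tau_1\ge1$, the trajectory is then in the invariant cone $|V|\le-U/2$. In this cone $y\asymp-x\asymp|U|$ and $|U|'\ge cU^2$. So $z$ reaches $z_0$ within a further time $O(e^{-\tau_1}/X)$ in $l$. Letting $t\to0$ and then $\tau_1\to\infty$ gives
$$l_*\sim\frac{2\pi}{\sqrt3\,X}.$$

At $L_*=e^{l_*}$ we have $y\ge cz_0$ and $x\le-cz_0$. Since $z_0$ is small, Proposition 8(a) and $\alpha\le\vartheta+Cm$ give $d(L_*)\ge cz_0$ and $\beta\alpha(L_*)^2\le1-cz_0$. By Lemma 6(b), $\chi\le L_*(\log L_*)^C$.

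In the other direction, $c\le\theta_{L_*}\le C\,\mathbb Ea\le C\chi/L_*$. Thus $\log\chi\sim l_*$, which is the second formula of (C). ∎

## References

[ACCN] M. Aizenman, J. T. Chayes, L. Chayes, C. M. Newman, Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models, *J. Stat. Phys.* 50 (1988), 1.

[AN] M. Aizenman, C. M. Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986), 611.

[AYH] P. W. Anderson, G. Yuval, D. R. Hamann, Exact results in the Kondo problem II, *Phys. Rev. B* 1 (1970), 4464.

[B1] D. Bhattacharya, Universal critical jump for inverse-square Ising ferromagnets, arXiv:2610.36131.

[B2] D. Bhattacharya, Universal critical relations and nonuniversal scaling in inverse-square Ising chains, arXiv:2611.11546.

[BH] J. Bäumler, T. Hutchcroft, A discontinuous percolation phase transition on the hierarchical lattice, arXiv:2512.12124.

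[C] J. L. Cardy, One-dimensional models with $1/r^2$ interactions, *J. Phys. A* 14 (1981), 1407.

[DGT] H. Duminil-Copin, C. Garban, V. Tassion, Long-range models in 1D revisited, arXiv:2011.04642.

[DT] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016), 725.

[GH] A. Georgakopoulos, J. Haslegrave, A time-invariant random graph with splitting events, arXiv preprint, November 2019.

[H] T. Hutchcroft, Critical long-range percolation I: High effective dimension, arXiv:2508.18807.

[IN] J. Z. Imbrie, C. M. Newman, An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models, *Comm. Math. Phys.* 118 (1988), 303.

[LM] E. Luijten, H. Meßingfeld, Criticality in one dimension with inverse square-law potentials, *Phys. Rev. Lett.* 86 (2001), 5305.

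[NS] C. M. Newman, L. S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, *Comm. Math. Phys.* 104 (1986), 547.
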